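\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Fully nonlinear equations in conformal geometry]
{Existence and compactness for fully nonlinear equations in
conformal geometry beyond positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of prescribing a smooth concave symmetric
function $f$ of the Schouten tensor in a conformal class. We determine
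exactly the cones for which every positive function can be prescribed on
every admissible manifold other than the sphere. When the prescribed
function is constant, we prove existence and compactness for every $f$ in
dimensions $n\le24$, and for an explicit range of cones in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g_0)$ is a smooth closed connected Riemannian manifold of
dimension $n\ge3$, and
$A_g=\frac1{n-2}\big(Ric_g-\frac{R_g}{2(n-1)}g\big)$ is the Schouten tensor
of a metric $g$. Given a smooth function $\varphi>0$, we look for a metric
$g$ conformal to $g_0$ such that the eigenvalues of $g^{-1}A_g$ satisfy
\begin{equation}\label{eq}
f(\lam(A_g))=\varphi,\qquad \lam(A_g)\in\Ga .
\end{equation}
Metrics with $\lam(A_g)\in\Ga$ are called \emph{admissible}. Write
$\sigma_k$ for the elementary symmetric polynomials and
$\Ga_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Our standing assumptions are:
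\begin{itemize}
\item[(f1)] $\Ga$ is an open convex symmetric cone with
$\Ga_n\subset\Ga\subsetneq\Ga_1$;
\item[(f2)] $f\in C^\infty(\Ga)\cap C^0(\ol\Ga)$ is symmetric, $f=0$ on
$\p\Ga$, and $f>0$, $\p f/\p\lam_i>0$ in $\Ga$;
\item[(f3)] $f$ is concave and homogeneous of degree one.
\end{itemize}
These are the conditions of X.-J. Wang \cite{W} for smooth $f$, since other
degrees of homogeneity reduce to degree one by taking a power. The
excluded cone $\Ga_1$ carries only the scalar curvature equation.

We measure the cone by the numbers $\mu\in[0,n-1)$ and $\kappa<n-2$ defined by
\begin{equation}
(-\mu,1,\dots,1)\in\p\Ga,\qquad \kappa=n\,\frac{\mu-1}{\mu+1}.
\end{equation}
Averaging a vector of $\Ga$ over the permutations that fix its least entry,
one sees that
\begin{equation}\label{sigma}
\Ga\subset\Sigma_\delta:=\{\lam:\ \min\lam_i+\delta\sigma_1(\lam)>0\}
\quad\Longleftrightarrow\quad \delta\ge\frac{\mu}{n-1-\mu}.
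\end{equation}
In particular the cone forces $Ric_g\ge0$ exactly when $\kappa\le0$. Here
are some examples.

\smallskip\noindent
(i) For $f=(\sigma_k/\sigma_l)^{1/(k-l)}$ on $\Ga_k$, with $0\le l<k$ and
$k\ge2$, we have $\kappa=n-2k$.

\noindent
(ii) For the same functions of the Ricci eigenvalues,
$\kappa=(n-2)(n-k)/(n-1)$.

\noindent
(iii) For $f=\sigma_1-\theta|\lam|$ on $\{f>0\}$, with $0<\theta<1$, we have
$\kappa\to n-2$ as $\theta\to0$.

\smallskip
Interior estimates for \eqref{eq} are due to \cite{GW1,Ch,W}; see
\cite{CLL} for the optimal gradient estimate. For arbitrary $\varphi$, and
$M$ not conformal to the sphere, existence and compactness were proved for
$\kappa<0$ in \cite{GV,TW1} and \cite[Theorem 2.4]{W}, and for $\kappa\le0$
in \cite{LN1}; see also \cite{TW2}.

For $\varphi\equiv1$, A. Li and Y.Y. Li \cite{LL2} conjectured that a
solution exists whenever $g_0$ is admissible. When $\kappa>0$ this was known
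on locally conformally flat manifolds \cite{GW2,LL1,LL2,W} and for
$\sigma_2$ \cite{GeW,STW}, and there have been two recent advances. Li and
Nguyen \cite{LN2} treat general $f$ when the Weyl tensor satisfies $|W|>0$
($n\ge6$) or $|W|+|\nabla W|>0$ ($n\ge8$). Chen, Gao and Wu
\cite{CGW1,CGW2} prove existence and compactness for $\sigma_k$ when
$n\le N(k)$, where $N(k)$ is the exact bound for compactness. The value
$N(2)=26$ was first obtained in \cite{DLW,DLWY}.

We show here that the optimal form of \cite[Theorem 2.4]{W} has the
hypothesis $\kappa<2$. For $\varphi\equiv1$ we prove the conjecture of Li and
Li, together with compactness, if $n\le24$ or $\kappa<8$. There is no further
condition on $f$ and none on the Weyl tensor.

The general scheme, a Pohozaev inequality followed by the positive mass
theorem, is Schoen's, as developed in \cite{KMS}. The closest works are
\cite{LN2} and \cite{CGW1}, which also examine a single blow-up point
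through the inequality $\sigma_1\ge f$. Step 1 in Section 5 is a first order
version of the barrier and Harnack argument of \cite{LN2}. The comparison of
a spherical mean with the Green function is made for $\sigma_k$ in
\cite{CGW1}. Two points allow us to treat every $f$. First, the spherical
mean of the logarithm of the conformal factor satisfies two ordinary
differential inequalities, each with a first integral, and passing from one
to the other produces the exponent $\kappa$. Second, the nonlinearity of $f$
contributes a multiple of one universal quadratic form, whose sign can be
read from the Weyl tensor.

The results are stated in Section 2. Section 3 contains the differential
inequalities and Section 4 the quadratic forms. The a priori estimate is
proved in Section 5, existence in Section 6, and nonexistence in Section 7.

\section{Main results}

\begin{theorem}\label{T1}
Suppose that $g_0$ is admissible and $(M,g_0)$ is not conformal to the round
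sphere. If $\kappa<2$, then for every smooth $\varphi>0$ the set of solutions
of \eqref{eq} is nonempty and compact in $C^\infty$.
\end{theorem}

\begin{remark}
The condition $\kappa<2$ says that $\mu<\frac{n+2}{n-2}$. It always holds
for $n=3,4$. For $n\ge5$ it says that $\Ga\subset\Sigma_\delta$ for some
$\delta<\frac{n+2}{n(n-4)}$, whereas \cite{W} requires $\delta<\frac1{n-2}$
and \cite{LN1} requires $\delta\le\frac1{n-2}$. In example (i) it adds the
case $n=2k+1$.
\end{remark}

For each $f$, the condition is also necessary.

\begin{theorem}\label{T2}
Suppose $\kappa\ge2$. On the round projective space $S^n/\{\pm1\}$, equation
\eqref{eq} with $\varphi=\exp(Lx_{n+1}^2)$ has no solution when $L$ is large.
\end{theorem}

For the scalar curvature the corresponding statements go back to Escobar
and Schoen \cite{ES} and to Bianchi \cite{Bi}. When $\varphi$ is constant we
can go much further.

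\begin{theorem}\label{T3}
Suppose that $g_0$ is admissible and $(M,g_0)$ is not conformal to the round
sphere. If $n\le24$, or if $\kappa<8$, then the set of solutions of
\eqref{eq} with $\varphi\equiv1$ is nonempty and compact in $C^\infty$.
\end{theorem}

\begin{remark}
Compactness fails for $\sigma_k$ with $k\ge28$ and $n=2k+8$ \cite{CGW2}, so
$\kappa<8$ cannot be replaced by $\kappa\le8$. For $\sigma_1$, compactness
holds exactly when $n\le24$ \cite{KMS,Br,BM}. Thus $24$ is the last dimension
in which it holds for all pairs $(f,\Ga)$, the linear one included.
\end{remark}

\begin{remark}
We do not settle the existence conjecture when both $n\ge25$ and
$\kappa\ge8$. We also use the smoothness of $f$, so the Pucci type operators
admitted in \cite{W} are not covered.
\end{remark}

We normalize $f(1,\dots,1)=n$. By symmetry and (f3), there is a constant
$c_f\ge0$ such that
\begin{equation}\label{cf}
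\sigma_1\ge f\ \text{ in }\Ga,\qquad
(\sigma_1-f)(\lam)=c_f|\mathring\lam|^2
 +O\big(|\lam-(\tfrac12,\dots,\tfrac12)|^3\big),
\end{equation}
where $\mathring\lam$ is the trace-free part of $\lam$. For a background
metric $b$,
\begin{equation}\label{conf}
A_{e^{-2w}b}=\nabla^2w+dw\otimes dw-\tfrac12|\nabla w|^2b+A_b .
\end{equation}
Let $F_b(w)$ be $f$ of the eigenvalues of this tensor with respect to $b$.
We use the following known results for smooth admissible solutions.

\smallskip\noindent
(A) \emph{Interior estimates} \cite[Theorem 1]{Ch}. Let $v\ge0$ solve
$F_b(v)=\phi e^{(s-2)v}$ in a ball, with $0\le s\le2$. Then
$|\nabla v|+|\nabla^2v|\le C$ in the ball of half the radius, where $C$
depends only on $f$, the radius, and bounds for $b$ and $\|\phi\|_{C^2}$. If
$v$ and $1/\phi$ are bounded, higher estimates follow from the Evans--Krylov
and Schauder theorems.

\smallskip\noindent
(B) \emph{Liouville theorem} \cite{LL2}, \cite[Theorem 1.1]{CLL}. If $v$ solves
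this equation on Euclidean $\R^n$, with $\phi$ a positive constant and
$s\ge0$, then $s=0$ and $e^v=a+a'|y-y_0|^2$ with $a,a'>0$.

\smallskip\noindent
(C) \emph{Positive mass theorem} (\cite{SY1}; for all dimensions
\cite{SY2,BW}). A complete scalar flat manifold with one end, asymptotically
flat of order greater than $\frac{n-2}2$, has positive mass unless it is
isometric to $\R^n$.

\smallskip\noindent
One algebraic result of \cite{KMS} is quoted in Section 4.

\section{Spherical means}

We use conformal normal coordinates \cite{LP}. For $p\in M$ there is a
conformal metric $g_p=(1+O(r^2))g_0$ such that, in its normal coordinates
$x$ at $p$, with $r=|x|$,
\[
g_p=\exp h,\qquad h(x)x=0,\qquad h=O(r^2),\qquad \tr h=O(r^{2n}).
\]
Locally these data can be chosen to depend smoothly on $p$. Put
\[
J=\frac{R_{g_p}}{2(n-1)},\qquad
\varrho(r)=r^n+\sup_{|x|=r}\big(|h|+r|\p h|+r^2|\p^2h|\big).
\]

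We write $Ric'$, $R'$, $A'$, $W'$ for the linearizations of curvature at the
Euclidean metric. If $H(x)x=0$ and $\tr H=0$, then $x\cdot\dv H=0$ and
$2Ric'(H)_{ab}=\p_a\p_cH_{bc}+\p_b\p_cH_{ac}-\Delta H_{ab}$. Differentiating
the constraints and using the divergence theorem, we get
\begin{equation}\label{lin}
Ric'(H)(x,x)=0,\qquad
R'(H)\perp 1,x_1,\dots,x_n\ \text{ on each sphere }\{|x|=r\}.
\end{equation}

Let $g=e^{-2w}g_p$ be admissible and write $\sigma_1=\sigma_1(\lam(A_g))$.
A bar denotes the Euclidean mean over $\{|x|=r\}$. Set
\[
m=\ol w-\log r,\qquad V=r^2\,\ol{|\nabla(w-\ol w)|_{g_p}^2}.
\]
For radial functions a prime denotes $r\,d/dr$.

\begin{lemma}\label{Lmean}
Let $0<\tau<n-2$ and $\tau\ge\mu-1$. There are $r_0\in(0,1)$ and $C$,
independent of $p$ and $g$, such that for $r\le r_0$ we have $|m'|\le C$,
$|r^2\ol J|\le C\varrho^2$, and
\begin{align}
m''+\tfrac{n-2}2(1-m'^2)&=r^2\,\ol{e^{-2w}\sigma_1}+\tfrac{n-2}2V-r^2\ol J
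 +O\big(r^{2n}(1+V)\big),\label{tr}\\
m''+\tfrac\tau2(1-m'^2)&\ge-C\varrho^2,\label{cone}\\
m'-1&\le Cr^{n-2}\Big(1+\int_r^{r_0}\varrho(\rho)^2\rho^{1-n}\,d\rho\Big).
\label{up}
\end{align}
\end{lemma}

\begin{proof}
The computation giving \eqref{lin} applies to $h$, up to terms in $\tr h$.
Hence the means of $r^2J$ and $r^2A_{g_p}(\p_r,\p_r)$ are $O(\varrho^2)$. Next,
\[
\Delta w=\p_a(g_p^{ab}\p_bw)+\tfrac12g_p^{ab}\,\p_a(\tr h)\,\p_bw .
\]
Since $g_p^{ab}x_b=x_a$, the mean of the first term is the Euclidean
Laplacian of $\ol w$. Also $r^2\ol{|\nabla w|^2}=(m'+1)^2+V$. So the mean of
the trace of \eqref{conf} gives \eqref{tr}, with the error
$O(r^{2n}(1+|m'|+V))$. As $\sigma_1>0$, for small $r$ we have
$m''\ge m'^2/4$ wherever $|m'|\ge2$. Since $m'\to-1$ as $r\to0$, it follows
that $m'\ge-2$. If $m'\ge5$ at a radius $r$, then $m'$ becomes infinite
before the radius $er$. After decreasing $r_0$ we therefore have $|m'|\le5$,
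and \eqref{tr} follows.

The radial lines are unit speed geodesics, so \eqref{conf} also gives
\[
r^2\,\ol{A_g(\p_r,\p_r)}\le m''-\tfrac12(1-m'^2)+\tfrac12V+C\varrho^2 .
\]
Define $\delta$ by $\tau=\frac{(n-2)\delta-1}{1+\delta}$. By \eqref{sigma},
$A_g(\p_r,\p_r)+\delta e^{-2w}\sigma_1\ge0$. Taking the mean and using
\eqref{tr}, we obtain
\[
m''+\tfrac\tau2(1-m'^2)\ge\big(\tfrac\tau2-Cr^{2n}\big)V-C\varrho^2 ,
\]
which gives \eqref{cone}. Finally, where $\xi=m'-1$ is positive, \eqref{tr}
gives $\xi'\ge(n-2)\xi-C\varrho^2$. Integrating from $r$ to the next zero of
$\xi$, or to $r_0$, we get \eqref{up}.
\end{proof}

Let $\V_D$ be the space of symmetric matrices $H(y)$ whose entries are
polynomials with terms of degrees $2,\dots,D$, and which satisfy $H(y)y=0$
and $\tr H=0$. It is zero if $D<2$. The inversion $y=z/|z|^2$ pulls $\exp H$
back to $|z|^{-4}\exp\hat H$, where $\hat H(z)=H(z/|z|^2)$.

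\begin{lemma}\label{Lalg}
Let $H\in\V_d$ be homogeneous of degree $d$, with $2\le d\le\frac{n-2}2$.
Suppose that on some annulus centred at $0$ the tensor $A'(\hat H)$ is a
limit of Hessians in the sense of distributions. Then $H=0$.
\end{lemma}

\begin{proof}
The linearized Cotton tensor of $\hat H$ vanishes on the annulus, and by
homogeneity on $\R^n\setminus\{0\}$. By the second Bianchi identity,
$W'(\hat H)$ is closed and divergence free, so its entries are harmonic.
They are homogeneous of degree $-d-2\in[2-n,0)$, because $n\ge6$. Hence
$W'(\hat H)=K|z|^{2-n}$ with $K$ constant, and the vanishing of the
divergence forces $K=0$.

By conformal invariance $W'(H)=0$. The Bianchi identity then gives
$A'(H)=\p^2\phi$ with $\phi$ a homogeneous polynomial of degree $d$. By
\eqref{lin},
\[
(n-2)d(d-1)\phi+|y|^2\Delta\phi=0 .
\]
The eigenvalues of $|y|^2\Delta$ on homogeneous polynomials are nonnegative,
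so $\phi=0$. Thus the whole linearized curvature tensor of $H$ vanishes. Its
component $(y,\cdot,y,\cdot)$ is $-\frac12d(d+1)H$, so $H=0$.
\end{proof}

\section{Two quadratic forms}

Let $g_*=e^{-2w_*}|dy|^2$, with $w_*=\log\frac{1+|y|^2}2$, be the unit round
metric. With $t=\log|y|$ it equals $\cosh^{-2}t\,(dt^2+g_{S^{n-1}})$. Let
$2D<n-2$ and $H\in\V_D$. Write the scalar curvature of $\exp(\eps H)$ as
$2(n-1)(\eps J_1+\eps^2J_2+\cdots)$, and consider
\begin{equation}\label{psi}
(\Delta_{g_*}+n)\psi=-e^{2w_*}J_1\ \text{ in }\R^n,\qquad
\psi(0)=0,\quad \p\psi(0)=0 .
\end{equation}
The right side is integrable on $S^n$, and by \eqref{lin} it has no
components along $1,y_1,\dots,y_n$ on the spheres $|y|=\mathrm{const}$. So
there is a solution $\psi_H$ with no such components, and
$\p^l\psi_H=O(|y|^{\deg H-l})$ at infinity. It is the only solution that is
$O(|y|^\gamma)$ for some $\gamma<n-2$. Indeed, the difference of two such
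solutions extends across infinity to a first spherical harmonic whose
$1$-jet vanishes at a point.

The derivative at $\eps=0$ of $A_g-\frac12g$ along
$g=e^{-2(w_*+\eps\psi_H)}\exp(\eps H)$ is
\begin{equation}\label{B}
B_H=A'(H)+\frac{y\cdot\p H}{1+|y|^2}+\nabla^2_{g_*}\psi_H+\psi_Hg_* .
\end{equation}
It is trace free by \eqref{psi}. Define
\begin{gather*}
S_H=n\cosh^{-2}t\ \ol{\psi_H^2}
 +\tfrac{n-2}2|y|^2\,\ol{|\p\psi_H|^2}-|y|^2\,\ol{J_2},\\
I(H)=\int_{\R}\frac{\tanh t}{\cosh^{n-2}t}\,S_H\,dt,\qquad
Q(H)=\int_{\R}\frac{\tanh t}{\cosh^{n}t}\,\ol{|B_H|_{g_*}^2}\,dt .
\end{gather*}
The first integral converges. The second may be $+\infty$.

\begin{lemma}\label{LI}
If $n\le24$ or $D\le3$, then $I(H)>0$ for $H\ne0$.
\end{lemma}

\begin{proof}
Put $\psi=\psi_H$ and $j_l=|y|^2J_l$. On the cylinder, \eqref{psi} reads
\[
\dv(\cosh^{2-n}t\,\nabla\psi)+n\cosh^{-n}t\,\psi=-\cosh^{2-n}t\ j_1 .
\]
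Multiplying by $\p_t\psi-(n-2)\psi\tanh t$ and integrating by parts gives
\[
\int\frac{\tanh t}{\cosh^{n-2}t}
 \Big(\frac{n\psi^2}{\cosh^2t}+\frac{n-2}2|\nabla\psi|^2\Big)
 =\int\cosh^{2-n}t\ \psi\,\p_tj_1 .
\]
Hence
$I(H)=\int\cosh^{2-n}t\ \ol{\big(\psi\,\p_tj_1-\frac1{n-2}\p_tj_2\big)}\,dt$.
Let $U=(1+|y|^2)^{(2-n)/2}$ and $Z=-\frac{n-2}2U\psi$, so that
$\Delta Z+n(n+2)U^{4/(n-2)}Z=\frac{n-2}2J_1U$. Then $I(H)$ is a positive
multiple of
\[
-\int_{\R^n}\Big[U^2\big(\tfrac12y\cdot\p+1\big)J_2
 +2UZ\big(\tfrac12y\cdot\p+1\big)J_1\Big]dy .
\]
This is the Pohozaev quadratic form of the Yamabe problem. By
\cite[Proposition A.4]{KMS} it is positive definite on $\V_D$ for $n\le24$.

Now let $D\le3$. Then $J_1=0$ by \eqref{lin}, so $\psi=0$. One has
$8(n-1)\ol{J_2}=-\ol{|\p H|^2}+2\,\ol{|\dv H|^2}$, and this is negative for
nonzero homogeneous $H$ of degree $2$ or $3$; see \cite[Remark 3.3]{LN2}.
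By parity the two degrees do not interact. So $S_H$ is strictly increasing
in $t$. The weight in $I$ is odd, and positive for $t>0$, so $I(H)>0$.
\end{proof}

To treat $Q$ we need an inequality for the integrals
\[
N_{a,b}(q)=\int_0^\infty(s-1)\,q(s)^2s^{b-1}(1+s)^{-a-b}\,ds ,
\]
where $q$ is a real polynomial with $2\deg q+1<a$.

\begin{lemma}\label{L1d}
We have $N_{a,b}(q)\ge0$ if $q$ is constant and $b\ge a$, and also if
$a\le9$ and $b\ge a+5$.
\end{lemma}

\begin{proof}
The mean of $s$ for the weight $s^{b-1}(1+s)^{-a-b}$ is $b/(a-1)$, which
settles the first case. In the second case
$N_{a,b}\ge2^{a+5-b}N_{a,a+5}$, because $s/(1+s)$ is increasing. So we may
take $b=a+5$. The orthogonal polynomials of the weight are the Jacobi
polynomials
\[
q_j(s)=\sum_{l=0}^j(-1)^l\binom jl
 \frac{(a-j)(a-j-1)\cdots(a-j-l+1)}{b(b+1)\cdots(b+l-1)}\,s^l,
 \qquad 2j-1<a .
\]
By Gauss quadrature, the determinant of $N_{a,b}$ on polynomials of degree
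less than $j$, in an orthonormal basis, is $\prod(s_l-1)$, where $s_l>0$ are
the zeros of $q_j$. It has the sign of $q_j(1)$. Only $j\le4$ can occur, and
for $j=1,2,3,4$ the number $b(b+1)\cdots(b+j-1)\,q_j(1)$ equals
\[
6,\qquad 60-2a,\qquad 900-60a,\qquad 12(a^2-141a+1538).
\]
These are positive for $a\le9$, and Sylvester's criterion applies.
\end{proof}

\begin{lemma}\label{LQ}
If $n\le24$ or $D\le3$, then $0\le Q(H)\le+\infty$.
\end{lemma}

\begin{proof}
Let $H\ne0$ have degree $d$ and top part $H^{(d)}$. Formula \eqref{B} holds
also in the coordinates $z=y/|y|^2$, with $\hat H$ in place of $H$. So near
$z=0$,
\[
B_H=A'(\hat H^{(d)})+\p^2\psi_H+O(|z|^{-d-1}).
\]
Suppose $2d\ge n-4$. If $B_H$ were square integrable, then
$\rho^{d+2}B_H(\rho z)\to0$ in $L^2$ of an annulus as $\rho\to0$, and
Lemma \ref{Lalg} would give $H^{(d)}=0$. Hence $Q(H)=+\infty$.

Suppose now that $2d<n-4$. Along the family defining $B_H$, subtract from
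the curvature tensor of $g$ the tensor of constant curvature one formed
with $g$, and let $\Omega$ be the derivative at $\eps=0$. The difference
vanishes at $\eps=0$, so $\Omega$ satisfies both Bianchi identities for
$g_*$. Therefore the Lanczos--Lovelock tensor (cf.\ \cite{Lo})
\[
E^a_b=\delta^{a\,a_1a_2a_3a_4}_{b\,b_1b_2b_3b_4}\,
 \Omega^{b_1b_2}_{a_1a_2}\,\Omega^{b_3b_4}_{a_3a_4}
\]
is divergence free. Its trace is a nonzero multiple of
$e^{4w_*}|W'(H)|^2-4(n-2)(n-3)|B_H|^2_{g_*}$. The function $X=\tanh t$
satisfies $\nabla^2_{g_*}X=-Xg_*$, so $X\tr E=-\dv(E\nabla X)$. The flux of
$E\nabla X$ through $\{|z|=\rho\}$ is $O(\rho^{n-2d-4})$. Hence, with a
constant $c>0$,
\begin{equation}\label{QW}
Q(H)=c\int_{\R^n}(|y|^2-1)(1+|y|^2)^{3-n}\,|W'(H)|^2\,dy .
\end{equation}
Expand the entries of $W'(H)$ in terms $q(|y|^2)Y$, where the $Y$ are
homogeneous harmonic polynomials, orthonormal on the unit sphere. If $Y$ has
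degree $l$, then $l+2\deg q\le d-2$. So \eqref{QW} is a positive combination
of integrals $N_{a,b}(q)$ with
\[
a=\tfrac n2-3-l>2\deg q+1,\qquad b=\tfrac n2+l .
\]
If $d\le3$, each $q$ is constant and Lemma \ref{L1d} finishes the proof. If
$n\le24$, it applies to all terms with $l\ge1$.

To deal with $l=0$, split $\V_d$ into isotypic components for $O(n)$. They are
orthogonal for the invariant form $Q$. Let $\mathcal W$ be the irreducible
representation on algebraic Weyl tensors. On components of other types, the
spherical means of $W'(H)$ vanish by Schur's lemma, so $l=0$ does not occur.

The restriction of $\mathcal W$ to $O(n-1)$ contains the trace-free
symmetric tensors exactly once. By Frobenius reciprocity, the component of
type $\mathcal W$ therefore consists of the sums
$H=\sum q_\nu(|y|^2)H_\nu$. Here the $H_\nu$ are an orthonormal basis of
the fields $K_{acbe}y_cy_e$ with $K\in\mathcal W$, and they are harmonic and
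divergence free. For such $H$ we have $\psi_H=0$ and
$A'(H)=-\frac1{2(n-2)}\Delta H$. By \eqref{B},
\[
(1+|y|^2)B_H=\sum\tilde q_\nu(|y|^2)H_\nu,\qquad
\deg\tilde q_\nu\le\deg q_\nu .
\]
By its definition, $Q(H)$ is then a positive multiple of
$\sum N_{a,b}(\tilde q_\nu)$ with $a=\frac n2-3\le9$ and $b=a+5$, and
Lemma \ref{L1d} applies again.
\end{proof}

\section{The a priori estimate}

Write $F=F_{g_0}$. Fix a smooth family of positive functions $\varphi_s$,
$0\le s\le2$, with $\varphi_s=\varphi$ for $s\le1$ and $\varphi_2=F(0)$.

\begin{theorem}\label{Tap}
Under the hypotheses of Theorem \ref{T1} or of Theorem \ref{T3} there is a
constant $C$ with the following property. If $s\in[0,2]$, $\Lambda>0$, and
$v$ is an admissible solution of
\begin{equation}\label{sub}
F(v)=\Lambda\varphi_se^{(s-2)v},\qquad \min_Mv=0,
\end{equation}
then $\Lambda\le C$.
\end{theorem}

The proof occupies this section. Choose $\beta$ with
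$\max(\kappa,0)<\beta<n-2$. We take $\beta<2$ in the case of
Theorem \ref{T1}, and $\beta<8$ if $n\ge25$. Put $\gamma=\beta/2$ and
$D=\lfloor\gamma\rfloor$, so that Lemmas \ref{LI} and \ref{LQ} apply. Then
choose $\tau>\max(\mu-1,0)$ with
\begin{equation}\label{tau}
\frac{n\tau}{\tau+2}<\beta .
\end{equation}
This implies $\tau<n-2$, and hence $\tau<\beta$.

Suppose there are solutions $(v_i,s_i,\Lambda_i)$ with $\Lambda_i\to\infty$.
We pass to subsequences freely and often omit the index. Let $v_i(p_i)=0$
and $p_i\to p$, and define $\eps=\eps_i$ by
$\Lambda\varphi_s(p_i)\eps^2=2n$. The metric
$g_i=4\eps^{-2}e^{-2v}g_0=e^{-2w}g_{p_i}$ satisfies
\[
f(\lam(A_{g_i}))=\tfrac n2\,\phi,\qquad
\phi=\frac{\varphi_s}{\varphi_s(p_i)}\,e^{sv}.
\]
Put $y=x/\eps$ and $t=\log|y|$, and write
\[
g_i=e^{-2\psi_i}\tilde g,\qquad \tilde g=e^{-2w_*}\exp h(\eps y).
\]
Then $\psi_i(0)=0$, $\p\psi_i(0)=0$ and $m=\log\cosh t+\ol{\psi_i}$. By (A)
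and (B), $s_i\to0$ and $\psi_i\to0$ in $C^\infty_{\rm loc}(\R^n)$. In
particular $\varphi_s=\varphi$ for large $i$.

Let $H_i\in\V_D$ be the Taylor polynomial of degree $D$ of $h(\eps y)$. With
any norm on $\V_D$, set
\[
\eta^2=\|H_i\|^2+s+\eps^\beta\ \longrightarrow\ 0 .
\]
For $r\le r_0$ we have
\begin{equation}\label{err}
\varrho\le C\eta(1+|y|)^\gamma,\qquad \phi\ge1-C\eta|y|^\gamma,\qquad
\ol{\log\phi}\ge-C\eta^2|y|^\beta .
\end{equation}
The first bound is Taylor's theorem. The others are trivial for constant
$\varphi$. Otherwise they follow from $\phi\ge1-Cr$,
$\ol{\log\phi}\ge-Cr^2$ and $\beta<2$.

\medskip\noindent
\emph{Step 1. Along a subsequence, $H_i/\eta\to H$, $s/\eta^2\to s_*$, and
$\psi_i/\eta\to\psi_H$ in $C^\infty_{\rm loc}$.}

Let $u=e^{-(n-2)\psi_i/2}$. Since $\sigma_1\ge f$,
\[
-\Delta_{\tilde g}u+\tfrac{n-2}2\big(\tfrac n2+O(\varrho\cosh^2t)\big)u
 \ge\tfrac{n(n-2)}4\,\phi\,u^{\frac{n+2}{n-2}} .
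\]
So at points where $t\ge0$ and $u<1$,
\[
\Delta_{\tilde g}(1-u)\ge-C(1-u)-C\eta\,e^{\gamma t}\cosh^2t .
\]
On the other hand, in the region $\{t\ge T_0,\ r\le r_0\}$, with $T_0$ large
and $r_0$ small,
\[
\Delta_{\tilde g}e^{\gamma t}
=\gamma\big(\gamma-(n-2)\tanh t+O(r^{2n})\big)e^{\gamma t}\cosh^2t
\le-c\,e^{\gamma t}\cosh^2t .
\]
For $T_0$ large and fixed, an interior maximum of $(1-u)e^{-\gamma t}$ in
this region is therefore at most $C\eta$. On $r=r_0$ this function is at most
$(\eps/r_0)^\gamma\le C\eta$. Put $\zeta=\eta+\sup_{t\le T_0}|\psi_i|$. It
follows that on each fixed ball, for large $i$,
\begin{equation}\label{one}
\psi_i\le C\zeta(1+|y|)^\gamma ,
\end{equation}
with $C$ independent of the ball.

On a fixed ball we subtract $f(\lam(A_{\tilde g}))$ from
$f(\lam(A_{g_i}))$. This gives a linear equation for $\psi_i$ whose
coefficients tend smoothly to those of $\Delta_{g_*}+n$. Its right side is
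$-e^{2w_*}J_1(H_i)+o(\eta)$ in every $C^l$. By \eqref{one}, the condition
$\psi_i(0)=0$, the Harnack inequality and Schauder estimates,
$\psi_i/\zeta$ subconverges to a solution $\psi$ of \eqref{psi} for
$H=\lim H_i/\zeta$.

The mean $\ol\psi$ is a regular radial solution of the homogeneous equation
which vanishes at $0$, so $\ol\psi=0$. Then \eqref{one} gives
$\ol{|\psi|}\le C(1+|y|)^\gamma$, and interior estimates give
$\psi=O(|y|^\gamma)$. Hence $\psi=\psi_H$. If $\eta/\zeta\to0$, then $H=0$
and $\psi=0$, which contradicts the definition of $\zeta$. So
$\zeta\le C\eta$, and Step 1 follows.

\medskip\noindent
\emph{Step 2. We have $H=0$ and $s_*=0$.}

Define
\[
P=e^{-(n-2)m}(1-m'^2)-e^{-nm},\qquad
S=m''+\tfrac{n-2}2(1-m'^2)-\tfrac n2e^{-2m}.
\]
Then $P\to0$ as $t\to-\infty$, and
\begin{equation}\label{P}
P'=-2m'e^{-(n-2)m}S .
\end{equation}
By \eqref{tr},
\begin{equation}\label{S}
S=e^{-2m}\Big(\ol{\sigma_1e^{-2(\psi_i-\ol{\psi_i})}}-\tfrac n2\Big)
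 +\tfrac{n-2}2V-r^2\ol J+O\big(r^{2n}(1+V)\big).
\end{equation}
We insert $\sigma_1=\frac n2\phi+(\sigma_1-f)$ and use \eqref{cf} and Step 1.
The terms of first order have mean zero. A nonconstant $\varphi$ contributes
$O(\eps^2+\eps\eta)$, which is $o(\eta^2)$ because then $\beta<2$. Hence,
uniformly on each half line $t\le T$,
\[
\eta^{-2}S\ \to\ S_H+\cosh^{-2}t\,
 \Big(c_f\,\ol{|B_H|^2_{g_*}}+\tfrac n2s_*\log(1+e^{2t})\Big).
\]
By \eqref{P}, there is $c_n>0$ such that
\begin{equation}\label{Pi}
-\lim_{T\to\infty}\lim_{i\to\infty}\frac{P(T)}{2\eta^2}
 =\Pi:=I(H)+c_fQ(H)+c_ns_* ,
\end{equation}
where the middle term is absent if $c_f=0$. By Lemmas \ref{LI} and \ref{LQ},
$\Pi\in(0,+\infty]$ unless $H=0$ and $s_*=0$.

Fix $\theta\in(0,1)$ with $\alpha:=(n-2)\theta-\beta>0$. Let $T$ be large,
and then $i$ large, so that $m'(T)>\theta$. Let $\mathcal I$ be the maximal
interval starting at $T$ on which $m'\ge\theta$ and $r\le r_0$. On
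$\mathcal I$ we have $m\ge\theta t-1$. By \eqref{S}, \eqref{err} and Jensen's
inequality,
\[
S\ge\tfrac n2e^{-2m}\big(e^{\ol{\log\phi}}-1\big)-C\varrho^2
 \ge-C\eta^2e^{\beta t}\quad\text{on }\mathcal I .
\]
So, with $C$ independent of $T$ and $i$,
\begin{equation}\label{tail}
P\le P(T)+C\eta^2e^{-\alpha T}\quad\text{on }\mathcal I .
\end{equation}

Suppose $\Pi>0$. For a large fixed $T$ we get $P\le-c\eta^2$ on
$\mathcal I$, that is,
\[
m'^2\ge1-e^{-2m}+c\eta^2e^{(n-2)m}.
\]
Thus $m'>\theta$ on $\mathcal I$, and $\mathcal I$ extends to $r=r_0$. There
$m'^2\ge c\,\eps^{-\alpha}\to\infty$, contrary to Lemma \ref{Lmean}. This
proves Step 2.

\medskip
It follows that $\eta^2/\eps^\beta\to1$ and $\|H_i\|^2=o(\eps^\beta)$. By
\eqref{Pi}, \eqref{tail} and \eqref{err}, for a large fixed $T$ and all
large $i$,
\begin{equation}\label{small}
P\le\eps^\beta\ \text{ on }\mathcal I,\qquad
\varrho^2\le Cr^\beta\ \text{ for }\eps\le r\le r_0 .
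\end{equation}
Write $g_p=\exp h_\infty$ at the limit point $p$, and let $d\ge2$ be the
largest integer not exceeding $n$ with $h_\infty=O(r^d)$. The bound on $H_i$
gives $d>D$, so $2d>\beta>\tau$.

\medskip\noindent
\emph{Step 3. There is $r_1>0$ such that, locally uniformly in
$r\in(0,r_1]$,}
\begin{equation}\label{neck}
\limsup_{i\to\infty}\,(1-m')\le Cr^{2d},\qquad
\liminf_{i\to\infty}\,(m-t+\log2)\ge-Cr^{2d}.
\end{equation}

Define $m_*$ by $e^{-nm_*}=\eps^\beta$. On the part of $\mathcal I$ where
$m\le m_*$, \eqref{small} gives $1-m'^2\le2e^{-2m}$. Beyond this part we use
the first integral of \eqref{cone}:
\[
\big(e^{-\tau m}(1-m'^2)\big)'
 =-2m'e^{-\tau m}\big(m''+\tfrac\tau2(1-m'^2)\big)\le Ce^{-\tau m}\varrho^2 .
\]
By \eqref{up} and $\varrho\le Cr^2$ we have $m'\le1+Cr$. So
$m(t_2)-m(t_1)\le t_2-t_1+C$ for $t_1\le t_2$, and $e^m\le Cr/\eps$ on
$\mathcal I$. Also $e^{-(\tau+2)m_*}\eps^{-\tau}=\eps^{\alpha'}$, where
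$\alpha'=\beta(\tau+2)/n-\tau$ is positive by \eqref{tau}. Since
$1-m'\le(1-m'^2)^+$, we obtain on all of $\mathcal I$
\begin{equation}\label{slope}
1-m'\le2e^{-2m}+C\eps^{\alpha'}r^\tau
 +Cr^\tau\int_\eps^r\varrho(\rho)^2\rho^{-\tau-1}\,d\rho .
\end{equation}
By \eqref{small} the last term is at most $Cr^\beta$. So the right side is
less than $1-\theta$ for $r\le r_1$, with $r_1$ independent of $i$, and
$\mathcal I$ extends to $r=r_1$.

By dominated convergence the last term in \eqref{slope} has limit at most
$Cr^{2d}$. This gives the first inequality in \eqref{neck}. For the second,
integrate \eqref{slope} from $T'\ge T$ to $t$. The first term contributes at
most $Ce^{-2\theta T'}$, and $m(T')-T'+\log2\to\log(1+e^{-2T'})$. Now let
$i\to\infty$ and then $T'\to\infty$.

\medskip\noindent
\emph{Step 4. We have $2d>n-2$.}

Suppose not, and let $K\ne0$ be the term of degree $d$ in $h_\infty$. By
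\eqref{neck} and \eqref{up},
$\limsup|m'-1|\le Cr^{2d}|\log r|\le Cr^{d+1}$. For small $\rho$ choose
$i=i(\rho)$ large, and integrate \eqref{tr} over $\rho\le r\le2\rho$. This
gives
\[
\int_{\rho}^{2\rho}\Big(r^2\,\ol{e^{-2w}\sigma_1}+V+(m'-1)^2\Big)\frac{dr}r
 \le C\rho^{d+1}.
\]
Put $\chi=w-2\log r$, so that $r^2\ol{|\nabla\chi|^2}=V+(m'-1)^2$. By
\eqref{sigma}, $|\lam|\le C\sigma_1(\lam)$ in $\Ga$. Hence in the coordinates
$z=\rho x/|x|^2$, on the annulus $\frac12<|z|<1$,
\[
\|A_{g_i}\|_{L^1}+\|\p\chi\|_{L^2}^2\le C\rho^{d+1}.
\]
There $g_i$ is a constant multiple of
$e^{-2\chi}\exp(\rho^d\hat K+O(\rho^{d+1}))$, with the error measured in
$C^2$. By \eqref{conf}, $A'(\hat K)+\rho^{-d}\p^2\chi\to0$ in $L^1$ as
$\rho\to0$. This contradicts Lemma \ref{Lalg}.

\medskip\noindent
\emph{Step 5. The mass at $p$ is not positive.}

Since $R_{g_0}>0$, the conformal Laplacian of $g_{p_i}$ has a positive Green
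function $G_i\sim r^{2-n}$ with pole $p_i$. Away from $p$ these converge to
the Green function $G$ of $g_p$. The function
$u_i=(2\eps e^w)^{-(n-2)/2}$ is a positive supersolution on $M$, and
$r^{n-2}u_i\to(1+R^{-2})^{-(n-2)/2}$ on $|y|=R$. Apply the maximum principle
outside this sphere, and let $i\to\infty$ and then $R\to\infty$. We get
$\liminf u_i\ge G$ locally uniformly in $M\setminus\{p\}$. Since
$\ol{\log(r^{n-2}u_i)}=-\frac{n-2}2(m-t+\log2)$, \eqref{neck} gives
\begin{equation}\label{logG}
\ol{\log(1+\Phi)}\le Cr^{2d},\qquad\text{where }\ \Phi=r^{n-2}G-1 .
\end{equation}

The conformal Laplacian of $g_p$ maps $r^{2-n}$ to $O(r^{d-n})$. By the
standard estimates, $\p^l\Phi=O(r^{a-l})$ for every $a<\min(d,n-2)$. By Step 4
we may take $2a>n-2$. Then \eqref{logG} gives $\ol\Phi\le Cr^{2a}$.

The metric $G^{4/(n-2)}g_p$ is scalar flat. In the coordinates $z=x/|x|^2$ it
equals
\[
\big(1+\tfrac4{n-2}\Phi\big)|dz|^2+\hat h_\infty+O(|z|^{-2a}),
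\]
with corresponding bounds on derivatives, so it is asymptotically flat of
order $a$. The term $\hat h_\infty$ does not contribute to the mass, because
$\hat h_\infty z=0$ and $\tr\hat h_\infty=O(|z|^{-2n})$. So the mass is a
positive multiple of
\[
\lim_{r\to0}r^{3-n}\,\p_r\ol\Phi=(n-2)\lim_{r\to0}r^{2-n}\,\ol\Phi\le0 .
\]

By (C), $M\setminus\{p\}$ is conformal to $\R^n$, and therefore $M$ is
conformal to the sphere \cite{LP}. This contradiction proves
Theorem \ref{Tap}.\qed

\begin{remark}
The hypothesis that $n\le24$ or $\kappa<8$ entered only through the sign of
\eqref{Pi}. So Theorem \ref{T3} holds for every pair $(f,\Ga)$ such that
$I+c_fQ>0$ on $\V_{\lfloor\kappa/2\rfloor}\setminus\{0\}$.
\end{remark}

\section{Existence of solutions}

We prove Theorems \ref{T1} and \ref{T3} by a deformation with a nonlocal
term, a device used also in \cite{GV}. Let $\langle w\rangle$ be the mean of
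$w$ over $(M,g_0)$, and consider admissible solutions of
\begin{equation}\label{hom}
F(w)=\varphi_s\exp\big((s-2)w-s\langle w\rangle\big),\qquad 0\le s\le2 .
\end{equation}
For $s=0$ this is \eqref{eq} with $g=e^{-2w}g_0$.

The function $v=w-\min w$ solves \eqref{sub} with
$\Lambda=\exp(-2\min w-s\langle v\rangle)$. At a minimum point of $v$ we have
$\Lambda\varphi_s\ge F(0)$, and Theorem \ref{Tap} bounds $\Lambda$ from above.
By (A), $v$ is bounded in $C^2$, and then $\min w$ is bounded too. So the
solutions of \eqref{hom} are bounded in every $C^l$, uniformly in $s$, and
their eigenvalues stay in a compact subset of $\Ga$. This proves
compactness. It also shows that the degree \cite{L} of \eqref{hom} on the
admissible functions is defined and independent of $s$.

For $s=2$ the equation is $F(w)=F(0)e^{-2\langle w\rangle}$. Evaluating at a
maximum and at a minimum of $w$ gives $\langle w\rangle=0$. The strong
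maximum principle then gives $w=0$. The same argument shows that the
linearization at $0$ is injective, hence invertible. So the degree is
$\pm1$, and \eqref{eq} has a solution.\qed

\section{Nonexistence}

We prove Theorem \ref{T2}. As in \cite{Bi}, the problem is first reduced to
an ordinary differential equation. Suppose there is a solution. After
lifting and scaling, we have an antipodally invariant metric $g$ on $S^n$
with
\[
f(\lam(A_g))=n\varphi,\qquad \varphi=\exp\big(-L(1-x_{n+1}^2)\big).
\]

\noindent\emph{Symmetry.}
We use moving spheres as in \cite{LL1}. Take stereographic coordinates
centred at a point $o$ of the equator, so that $x_{n+1}=2y_n/(1+|y|^2)$. Let
$g^\rho$ be the pullback of $g$ by $y\mapsto\rho^2y/|y|^2$. Since $g$ is smooth
on $S^n$, we have $g^\rho\le g$ on $\{|y|\ge\rho\}$ for small $\rho$.

For $\rho<1$ and $|y|>\rho$ we have $\varphi(\rho^2y/|y|^2)\le\varphi(y)$,
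strictly if $y_n\ne0$, because $(1-\rho^2)(|y|^2-\rho^2)>0$. So the strong
maximum principle and the Hopf lemma, applied on the cap
$\{|y|\ge\rho\}\cup\{\infty\}$, continue the inequality $g^\rho\le g$ up to
$\rho=1$. Starting from $-o$ gives the reverse inequality. Hence $g$ is
invariant under the reflection in $o^\perp$, for every $o$ on the equator.

With $x_{n+1}=\tanh t$, it follows that $g=e^{-2m(t)}(dt^2+g_{S^{n-1}})$ and
$\varphi=\exp(-L/\cosh^2t)$. Antipodal invariance gives $m'(0)=0$. We shall
show that $m'(0)<0$ for large $L$. Constants below do not depend on $L$ or
$g$.

\medskip\noindent\emph{The radial equation.}
The eigenvalues are $(a,b,\dots,b)$, where
\[
b=\tfrac12e^{2m}(1-m'^2),\qquad a=e^{2m}m''-b,\qquad b'=m'(b-a).
\]
By (f2), $b-a$ and $b-\varphi$ have the same sign.

We claim that $b>\varphi$ for $t<0$. At a zero of $b-\varphi$ its derivative
is $-\varphi'>0$. So if the claim fails, then $b<\varphi$ near $-\infty$.
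There $m'<0$, so $b-\varphi$ is increasing. This is impossible, since
$b-\varphi\to0$ at the pole.

For $t<0$ we may thus write $m'=\tanh\theta$ and $q=b/\varphi>1$. Put
$\omega=-\varphi'/\varphi>0$, and define $K=K(q)$ by
$q\,f(1-K,1,\dots,1)=n$. Then $K=1-a/b$, and
\begin{equation}\label{ode}
\theta'=1-\tfrac12K,\qquad (\log q)'=K\tanh\theta+\omega .
\end{equation}
The function $K$ is smooth on $[1,\infty)$ and increases from $0$ to $1+\mu$,
with derivative $n$ at $q=1$. By concavity of $f$,
\[
(1+\mu)(q-1)\le qK\le n(q-1).
\]
Hence $\Theta(q)=\int_2^q\frac{d\xi}{\xi K(\xi)}$ satisfies
\begin{equation}\label{Theta}
\frac{\log(q-1)}n-C\le\Theta(q)\le\frac{\log q}{1+\mu},\qquad
\frac d{dt}\Theta(q)\ge\tanh\theta .
\end{equation}
Since $\mu>1$, there are $1<q_1<q_2$ such that $\theta'\ge c>0$ when
$q\le q_1$, and $\theta'\le-c$ when $q\ge q_2$.

Define $t_0<0$ by $\cosh^2t_0=L$. For $t\le t_0$ we have
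$\omega\ge ce^{2(t-t_0)}$, and $\int_{-\infty}^{t_0}\omega=1$. Integrating
$q'\ge-n(q-1)+\omega$ over $[t-1,t]$ gives
\begin{equation}\label{q}
q(t)-1\ge ce^{2(t-t_0)}\qquad\text{for }t\le t_0 .
\end{equation}

\medskip\noindent\emph{The bound $\theta(t_0)\le C$.}
Assume $\theta(t_0)>1$. Since $\theta\to-\infty$ as $t\to-\infty$, there is a
last time $t_1<t_0$ with $\theta(t_1)=1$. Put $\ell=t_0-t_1$. As
$\theta'(t_1)\ge0$, we have $q(t_1)\le q_2$.

On $[t_1,t_0]$ the function $\Theta(q)$ increases at a rate at least
$\tanh1$, so $q$ is increasing and spends a bounded time in $[q_1,q_2]$.
Before and after that time $\theta$ is monotone, with $|\theta'|\ge c$ and
$\theta\ge1$. Therefore $\int_{t_1}^{t_0}(1-\tanh\theta)\,dt\le C$. By
\eqref{Theta} and \eqref{q},
\[
\log q(t_0)\ge(1+\mu)\big(1-\tfrac2n\big)\ell-C\ge2\ell-C .
\]
The last inequality is exactly the hypothesis $\kappa\ge2$. On the other
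hand, \eqref{ode} gives $(2\theta+\log q)'\le2+\omega$, so
$2\theta(t_0)+\log q(t_0)\le2\ell+C$. Hence $\theta(t_0)\le C$.

\medskip\noindent\emph{Conclusion.}
On $[t_0,0)$, \eqref{ode} and $K<n$ give
\[
\log q\ge-n(t-t_0)+\frac L{\cosh^2t}-1
 \ge\tfrac14e^{2(t-t_0)}-n(t-t_0)-1 .
\]
So $q\ge q_2$ for $t\ge t_0+C$. Since $\theta'\le1$ always, we get
$\theta(0)\le C-c|t_0|$. This is negative for large $L$, which contradicts
$m'(0)=0$.\qed

\end{document}
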